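\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[margin=2.4cm]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}

\title{\textbf{The maximal charge and the charging energy of the two-component charged Bose gas}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We solve the ionization problem, to leading order, for Dyson's bosonic matter: $N$ bosons of unit mass and charges $\pm1$ in $\R^3$. The ground state energy of this system is known to be $-AN^{7/5}(1+o(1))$, but this formula is far too coarse to tell how much net charge a bound cluster can carry. We prove two results. (1) The largest net charge of a stable cluster of at most $N$ particles is asymptotic to $\frac15\sqrt{14A/5}\,N^{1/5}\log N$. (2) Up to this charge, the energy of the cluster depends on its charge like that of a conducting sphere, whose radius exceeds the size of the bulk by a factor of order $\log N$. The proofs rest on a representation of the many-body semigroup by mixed moments of a heat equation with imaginary noise.

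\medskip\noindent
\textsl{Keywords}: charged Bose gas; ionization problem; excess charge; Dyson's formula; sine-Gordon transformation; stochastic heat equation.

\noindent
\textsl{Mathematics Subject Classification}: 81V70, 81V73, 81Q10, 35Q40, 60H15.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background.}
The ionization problem asks for the largest net charge that a bound Coulomb system can carry; see \cite{Nam} for a review. Consider first a fixed nucleus of charge $Z$. It binds fewer than $2Z+1$ electrons \cite{Lieb}. It binds $Z+o(Z)$ fermionic electrons \cite{LSST}, and a recent preprint gives the bound $Z+C$ \cite{OAI}. It binds $t_cZ+o(Z)$ bosonic electrons, where $t_c\approx1.21$ \cite{BL,Sol90}.

This article treats the problem for the two-component charged Bose gas of Dyson \cite{Dyson}. Here all particles move, and there is no external potential. The mean electrostatic field does not bind them, so the cluster is held together by correlations alone. Its ground state energy has been determined to leading order. As far as we know, the order of magnitude of its maximal charge has been neither proved nor predicted.

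\subsection{The two-component charged Bose gas.}
Take $a$ particles of charge $e_i=1$ and $b$ particles of charge $e_i=-1$. Put $N=a+b$ and $Q=a-b$. The Hamiltonian on $L^2(\R^{3N})$ is
\[
H=H_{a,b}=T+V,\qquad T=-\frac12\sum_{i=1}^N\Delta_i,\qquad V=\sum_{i<j}\frac{e_ie_j}{|x_i-x_j|}.
\]
Let $E(a,b)$ be the bottom of its spectrum. Imposing Bose symmetry on each species does not change this number. The function $E$ is symmetric and subadditive, and $E(k,0)=0$. In particular it is nonincreasing in each variable.

We call $(a,b)$ \emph{stable} if $E(a,b)<E(a',b')+E(a-a',b-b')$ for every splitting into two nonempty parts. By the HVZ theorem, a stable system has a \emph{ground state}, that is, an eigenfunction with eigenvalue $E(a,b)$ after removal of the center of mass. Our object of study is
\[
Q_{\max}(N):=\max\{|a-b|:\ a+b\le N,\ (a,b)\text{ is stable}\}.
\]

Dyson \cite{Dyson} and Conlon, Lieb and Yau \cite{CLY} showed that the energy is of order $-N^{7/5}$. Lieb and Solovej \cite{LS} (lower bound) and Solovej \cite{Sol06} (upper bound) proved Dyson's formula
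\begin{equation}\label{dyson}
\lim_{N\to\infty}N^{-7/5}\min_{a+b=N}E(a,b)=-A<0,
\end{equation}
where
\[
-A=\inf_{\phi\ge0,\ \|\phi\|_2=1}\int_{\R^3}\Bigl(\tfrac12|\nabla\phi|^2-I_0\phi^{5/2}\Bigr),\qquad
I_0=\Bigl(\frac2\pi\Bigr)^{3/4}\int_0^\infty\bigl(1+x^4-x^2\sqrt{x^4+2}\bigr)dx .
\]
Formula \eqref{dyson} is the only result on this model that we use.

\subsection{Overview of the main results.}
The relevant scales are
\begin{equation}\label{scales}
\mu:=\frac75AN^{2/5},\qquad \kappa:=\sqrt{2\mu},\qquad R:=\frac{2\log N}{5\kappa},\qquad Q_*:=\mu R=\frac15\sqrt{\frac{14A}{5}}\;N^{1/5}\log N .
\end{equation}
Here $\mu$ is the energy needed to remove a particle from a neutral cluster, and $1/\kappa$ is the size of the bulk.

\paragraph{Part I: The maximal charge.} The first main theorem states that $Q_{\max}(N)\sim Q_*$. Thus bosonic matter, unlike a bosonic atom, is asymptotically neutral, but its excess charge is unbounded.

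\paragraph{Part II: The charging energy.} The second main theorem states that adding $Q\le Q_*$ positive particles to a neutral cluster changes its energy by $-\mu Q+Q^2/(2R)$, to leading order. So the cluster has capacitance $R$.

\medskip
There are three main difficulties.
\begin{enumerate}[label=(\roman*)]
\item The energies in question are of order $N^{3/5}\log N$. This is far below the error in \eqref{dyson}, so every comparison has to be made with the exact, unknown neutral energy.
\item The excess charge sits in the far tail of the cluster, beyond all but a fraction $N^{-4/5+o(1)}$ of the particles. The constant in \eqref{scales} requires the sharp decay rate of this tail, from above and from below.
\item Energy asymptotics alone cannot exclude very weakly bound states of larger charge.
\end{enumerate}

\subsection{Organization of the paper.}
Section \ref{s:main} states the results and discusses earlier work. Section \ref{s:outline} explains the ideas and introduces the main tools. The remaining sections contain the proofs.

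\paragraph{List of notations.}
\begin{itemize}[label={--}]
\item We assume $Q\ge0$. All statements are for large $N$, and $o(\cdot)$ refers to $N\to\infty$ with the auxiliary parameters fixed. The constants $c,C>0$ never depend on $N$, $Q$ or the state. A constant that multiplies $\delta$, $\eps^{1/5}$ or $\Gamma^{-1}$ is absolute.
\item $B_r$ is the ball of radius $r$ about $0$, and $r_{ij}=|x_i-x_j|$.
\item $\Lambda(2n):=E(n,n)$, and $\Lambda$ is extended to $[0,\infty)$ by linear interpolation. We put $K:=H-\Lambda(N)$ and write $K[\Psi]$ for its quadratic form.
\item $\langle\cdot\rangle$ and $\PP$ denote expectation and probability in the state under discussion. The mean charge density of $\Psi$ is $\sigma_\Psi$.
\item $D(\eta,\eta')=\frac12\iint\eta(x)\eta'(y)|x-y|^{-1}dxdy$ and $D(\eta)=D(\eta,\eta)$. With $f_r(x):=\min\{1,r/|x|\}$, the Schwarz inequality gives
\begin{equation}\label{cap}
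\Bigl(\int f\eta\Bigr)^2\le\frac{\|\nabla f\|_2^2}{2\pi}D(\eta),\qquad \Bigl(\int f_r\eta\Bigr)^2\le2rD(\eta).
\end{equation}
\item For a kernel $W$, $V_W:=\sum_{i<j}e_ie_jW(x_i,x_j)$.
\item $Y(x):=e^{-m|x|}/|x|$ with $m:=N^{3/10}$, so that $\kappa\ll m\ll\mu$. The probability density $y_m:=m^2Y/(4\pi)$ has the Coulomb potential $\mathcal L(x):=|x|^{-1}-Y(x)$, and $\mathcal L(0)=m$.
\item $\fe_i:=\frac12|\nabla_i\Psi|^2+\mu|\Psi|^2$ and $M(r):=\sum_i\int_{\{|x_i|>r\}}\fe_i$.
\item A function is \emph{$(\eps,L)$-centered} if, on its support, at most $\eps N$ particles lie outside $B_{L/\kappa}$.
\end{itemize}

\section{Main results}\label{s:main}

\subsection{The maximal charge.}
\begin{theorem}\label{thm:charge}
We have
\[
\lim_{N\to\infty}\frac{Q_{\max}(N)}{N^{1/5}\log N}=\frac15\sqrt{\frac{14A}{5}} .
\]
More precisely, the following holds for every $\eps_0\in(0,1)$ and all large $N$.
\begin{enumerate}[label=(\roman*)]
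\item If $a+b=N$ and $|a-b|\ge(1+\eps_0)Q_*$, then $H_{a,b}$ has no ground state.
\item There is a stable $(a,b)$ with $N-Q_*\le a+b\le N$ and $a-b\ge(1-\eps_0)Q_*$.
\end{enumerate}
\end{theorem}

\subsection{The charging energy.}
\begin{theorem}\label{thm:energy}
Let $N=a+b\to\infty$ with $0\le a-b=O(Q_*)$, and put $q:=\min\{a-b,Q_*\}$. Then
\[
E(a,b)=E(b,b)-\mu q+\frac{q^2}{2R}+o(N^{3/5}\log N).
\]
\end{theorem}

\begin{remark}
Part (i) of Theorem \ref{thm:charge} also excludes ground states at the edge of the essential spectrum. We do not claim that every $(a,b)$ with $|a-b|\le(1-\eps_0)Q_*$ is stable. The proofs use the symmetry between the two species, so they do not cover unequal masses.
\end{remark}

\subsection{Related literature and additional comments.}
\subsubsection{The ionization problem.}
The closest earlier result is the asymptotics $t_cZ$ for bosonic atoms \cite{BL,Sol90}; see \cite{BG} for recent explicit bounds. There the excess charge is a positive fraction of the particle number, and the leading order Hartree theory detects it. Here the leading order theory, Dyson's functional, does not involve the charge at all.

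The general scheme of finding the energy first and then excluding distant particles follows \cite{Sol90}. For the second step we average over cuts by hyperplanes. This idea is due to Frank, Killip and Nam \cite{FKN}, and Frank, Nam and Van Den Bosch \cite{FNV} applied it to the exterior of an atom. Smoothed hyperplane cuts of many-body states also appear in \cite{QOT}.

\subsubsection{Other tools.}
Lemma \ref{lem:dom} is a form of the sine-Gordon transformation and of Gaussian domination for charge-symmetric systems, as in Fr\"ohlich and Park \cite{FP}. Lee \cite{Lee} derived concavity in the particle number from H\"older's inequality for an auxiliary field. For real noise, the link between moments of the stochastic heat equation and many-body semigroups is well known; see \cite{BC,Wang}. Lemma \ref{lem:center} uses the sliding method of \cite{CLY}, and Proposition \ref{prop:decay} is an estimate of Agmon type. Section \ref{s:upper} uses a $c$-number substitution by coherent states, in the spirit of \cite{LSY}.

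\section{Proof outline}\label{s:outline}

\subsection{Heuristics for Theorem \ref{thm:energy}.}
Since a particle is bound with energy $\mu$, about $Ne^{-2\kappa r}$ particles lie outside $B_r$. The tail acts as a conductor as long as this number exceeds the excess charge, which is $N^{1/5+o(1)}$. This gives the radius $R$. Further charges are bound until the potential $Q/R$ reaches $\mu$, which gives $Q_*$.

To compare with the exact neutral energy we use the following lemma. Call a real symmetric kernel $W$ \emph{admissible} if it is continuous off the diagonal, $|x-y|\,|W(x,y)|$ is bounded, and $0\le\iint\eta W\eta\le2D(\eta)$ for all real Schwartz functions $\eta$.

\begin{lemma}\label{lem:dom}
The following holds for all $a,b\ge0$.
\begin{enumerate}[label=(\alph*)]
\item If $W$ is admissible and $m_1,\dots,m_N>0$ have average $\bar m$, then $-\sum_i\Delta_i/(2m_i)+V_W\ge\bar m\Lambda(N)$.
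\item If $\|\Psi\|=1$, then $K[\Psi]\ge D(\sigma_\Psi)$.
\item $\Lambda$ is concave, and $\Lambda(N)\sim-AN^{7/5}$.
\end{enumerate}
\end{lemma}

Apply (a) first with all masses equal to $2$, and then with the kernel $|x-y|^{-1}-W$. This gives
\begin{equation}\label{apriori}
T\le2K+2|\Lambda(N)|,\qquad V_W\le K\quad\text{for admissible }W.
\end{equation}
By (c), $\Lambda(k)/k$ is nonincreasing and $|\Lambda(k)|\le Ck^{7/5}$. Concavity also allows us to differentiate the asymptotics of $\Lambda$:
\begin{equation}\label{slope}
\begin{aligned}
\Lambda(N+k)-\Lambda(N)&=-(1+o(1))\mu k&&\text{if }|k|=o(N),\\
\Lambda(N-k)-\Lambda(N)&\ge(1-\eps)\mu k&&\text{if }0\le k\le\eps N.
\end{aligned}
\end{equation}

Since $H$ is translation invariant, we need a center. For $X\in\R^{3N}$, let each coordinate of $\cc(X)\in\R^3$ be the mean of those corresponding coordinates of the particles whose rank lies between $N/4$ and $3N/4$. The map $\cc$ is symmetric, Lipschitz and translation covariant, and $|\nabla\cc|^2\le C/N$. Fix $0\le\omega\in C_c^\infty(B_1)$ with $\int\omega^2=1$, and put
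\[
\omega_z(X):=\kappa^{3/2}\omega(\kappa(\cc(X)-z)),\qquad\text{so that}\qquad\int\omega_z^2\,dz=1 .
\]

\begin{lemma}\label{lem:center}
For each $\eps\in(0,1/8)$ there are $L,c,C>0$ and symmetric, translation invariant Lipschitz functions $\chi_g,\chi_b\ge0$ with $\chi_g^2+\chi_b^2=1$ and the following properties. For every $\Psi\in H^1$, the function $\omega_z\chi_g\Psi$ is $(\eps,L)$-centered when $z$ is taken as the origin. Moreover,
\begin{equation}\label{center}
K[\chi_b\Psi]\ge cN^{7/5}\|\chi_b\Psi\|^2,\qquad K[\chi_b\Psi]+\int K[\omega_z\chi_g\Psi]\,dz\le K[\Psi]+\frac{C\kappa^2}{N}\|\Psi\|^2 .
\end{equation}
\end{lemma}

\paragraph{Proof ideas for the lower bound.} We remove exterior particles at random and apply Lemma \ref{lem:dom}(b) to those that remain. This shows that each exterior particle costs $\mu$, which gives the decay rate $2\kappa$ and the lower bound on the energy.

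\paragraph{Proof ideas for the upper bound.} We have to show that the tail of a neutral cluster is populated in most directions. Take the geometric mean of the wave function and its image under the exchange of a positive and a negative particle. In the Feynman--Kac formula for this mean, the field of all other particles cancels, so the pair moves freely. This gives the sharp lower bound on the tail. We then add charge by displacing highly occupied modes in a shell near radius $R$.

\subsection{Heuristics for Theorem \ref{thm:charge}.}
If $Q\ge(1+\eps_0)Q_*$, the energy bounds force a fixed fraction of $Q$ positive particles to distances much larger than $R$. Only $o(Q)$ negative particles can be there. Cutting along planes that miss the bulk then shows that the repulsion among the distant particles is incompatible with a ground state.

\subsection{Organization of the proofs.}
Section \ref{s:thms} deduces the theorems from three propositions. Section \ref{s:tools} proves Lemmas \ref{lem:dom} and \ref{lem:center}. The three propositions are proved in Section \ref{s:lower}, in Sections \ref{s:tail} and \ref{s:upper}, and in Section \ref{s:non}.

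\section{Proofs of Theorem \ref{thm:charge} and Theorem \ref{thm:energy}}\label{s:thms}

\begin{proposition}\label{prop:lower}
Let $\delta\in(0,1/20)$ and $R':=(1+2\delta)R$. There is $\eps\in(0,1/8)$ such that, for every fixed $L$, all normalized $(\eps,L)$-centered $\Psi$ and all $\lambda\in[0,2]$,
\begin{equation}\label{lower}
\frac{1+\delta}{\mu}K[\Psi]\ge\lambda Q-(1+2\delta)\frac{\lambda^2Q_*}{2}+\Bigl\langle\sum_{i:\,|x_i|>R'}\Bigl[1-\lambda e_i\Bigl(1-\frac{R'}{|x_i|}\Bigr)\Bigr]\Bigr\rangle-o(Q_*).
\end{equation}
\end{proposition}

\begin{proposition}\label{prop:upper}
Let $0\le Q=o(N)$ and $q=\min\{Q,Q_*\}$. Then
\[
E(a,b)\le E(b,b)-\mu q+\frac{q^2}{2R}+o(\mu Q_*).
\]
\end{proposition}

\begin{proposition}\label{prop:non}
Let $\eps_0\in(0,1)$. If $N$ is large and $Q\ge(1+\eps_0)Q_*$, then $H_{a,b}$ has no ground state.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:energy}]
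The upper bound is Proposition \ref{prop:upper}. For the lower bound, decompose an arbitrary state by \eqref{center}. Apply \eqref{lower} with $\lambda=q/Q_*\le1$ to the centered pieces; the sum in \eqref{lower} is then nonnegative. The remaining piece has a much larger energy. Since $\delta$ is arbitrary,
\[
E(a,b)-\Lambda(N)\ge\mu(Q-q)+\frac{q^2}{2R}-o(\mu Q_*).
\]
Finally, $\Lambda(N)=E(b,b)-(1+o(1))\mu Q$ by \eqref{slope}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:charge}]
Part (i) is Proposition \ref{prop:non}. For (ii), choose $(a,b)$ with $a+b=N$ and $Q_*\le a-b\le Q_*+2$. By Theorem \ref{thm:energy}, $E(a,b)-\Lambda(N)=(\frac12+o(1))\mu Q_*$. By repeated splitting, $E(a,b)$ is a sum of energies of stable clusters. Let the largest of them be $(a_1,b_1)$, with $N_1=N-k$ particles and charge $q_1$.

Since $\Lambda(j)/j$ is nonincreasing, $E(a,b)\ge N\Lambda(N_1)/N_1$, and hence $k=o(N)$. By subadditivity, the other clusters have total energy at least $\Lambda(k)=-o(\mu k)$. With \eqref{slope} we obtain
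\[
(\tfrac12+o(1))\mu Q_*\ge E(a_1,b_1)-\Lambda(N_1)+(1-o(1))\mu k .
\]
So $k\le Q_*$. Since $|q_1-(a-b)|\le k$, we have $q_1\ge Q_*-k\ge0$. If $q_1\le Q_*$, then by Theorem \ref{thm:energy} the right-hand side is at least
\[
\frac{q_1^2}{2R}+\mu(Q_*-q_1)-o(\mu Q_*)=\frac{\mu Q_*}{2}+\frac{(Q_*-q_1)^2}{2R}-o(\mu Q_*).
\]
Therefore $q_1\ge(1-o(1))Q_*$, which proves (ii). The limit follows from (i) and (ii), because $Q_*$ increases to infinity with $N$.
\end{proof}

\section{Imaginary noise and concentration of the bulk}\label{s:tools}

\subsection{Proof of Lemma \ref{lem:dom}.}
Convolve $W$ and the Coulomb kernel in both variables with the same narrow Gaussian. The kernels become bounded and smooth, and they remain ordered as quadratic forms. As the width tends to zero, expectations in $H^1$ states converge, and so do the Coulomb ground state energies. It therefore suffices to treat the regularized kernels, with $\Lambda$ and $D$ defined accordingly.

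\paragraph{Step 1: Moments.} Let $\xi_W(\gamma)$ be the centered Gaussian process, indexed by continuous paths on $[0,t]$, with covariance $\int_0^tW(\gamma_s,\gamma'_s)ds$. Let $h(x)=e^{-|x|^2}$, and put
\[
u_{W,m_i}:=\int dx\,h(x)\,\mathbf E_x\Bigl[h(\gamma_t)\exp\Bigl(\mathrm i\,\xi_W(\gamma)+\frac12\int_0^tW(\gamma_s,\gamma_s)ds\Bigr)\Bigr],
\]
where $\mathbf E_x$ averages over a Brownian motion with generator $\Delta/(2m_i)$. This is the solution of the It\^o heat equation with imaginary multiplicative noise, tested against $h$. Let $H_W$ be the operator in (a). Gaussian integration and the Feynman--Kac formula give
\begin{equation}\label{moments}
\EE\Bigl[\prod_{e_i=1}u_{W,m_i}\prod_{e_i=-1}\overline{u_{W,m_i}}\Bigr]=\langle h^{\otimes N},e^{-tH_W}h^{\otimes N}\rangle .
\end{equation}
Since $h>0$ and the semigroup preserves positivity, $-t^{-1}\log$ of this quantity tends to $\inf\operatorname{spec}H_W$.

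\paragraph{Step 2: H\"older's inequality.} Write $u$ for the variable with the Coulomb kernel and unit mass. By \eqref{moments}, $-t^{-1}\log\EE|u|^{2n}\to\Lambda(2n)$. Moments are log-convex. Hence $\Lambda$ is concave, and $\EE|u|^N\le e^{-t\Lambda(N)+o(t)}$ for every integer $N$.

The Coulomb process is the sum of $\xi_W$ and an independent Gaussian process. So $u_{W,m_i}$ is a conditional expectation of the corresponding Coulomb variable, and its $L^N$ norm is no larger. When the regularization is removed, the Coulomb energies for mass $m_i$ are $m_i$ times those for mass $1$, by scaling. H\"older's inequality in \eqref{moments} now gives (a). In particular $\Lambda(2n)=\min_{a+b=2n}E(a,b)$, so \eqref{dyson} completes the proof of (c).

\paragraph{Step 3: An external charge.} For real $\eta\in C_c^\infty$, let $\xi(\eta)$ be the integral against $\eta$ of the Coulomb process on constant paths. Insert the unimodular factor $e^{\mathrm i\xi(\eta)}$ in \eqref{moments}. This adds to $H$ the interaction with $\eta$ and the self-energy of $\eta$, and it leaves the upper bound $\EE|u|^N$ unchanged. Thus $K[\Psi]+2D(\sigma_\Psi,\eta)+D(\eta)\ge0$. Letting $\eta\to-\sigma_\Psi$ gives (b). \qed

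\subsection{Proof of Lemma \ref{lem:center}.}
Here and below we use the IMS formula in the following form. Give particle $i$ the label $\alpha$ with probability $p_\alpha(x_i)$, independently of the others. This splits $\Psi$ into the pieces $\Psi\prod_i\sqrt{p_{\alpha_i}(x_i)}$. The mean kinetic energy of the particles labelled $\alpha$ is then $\frac12\sum_i\|\nabla_i(\sqrt{p_\alpha(x_i)}\Psi)\|^2$, and the total kinetic energy increases by $\frac12\langle\sum_{i,\alpha}|\nabla\sqrt{p_\alpha}(x_i)|^2\rangle$.

\paragraph{Step 1: Spread-out configurations.} Put $N'=(1-\eps/2)N$ and $\rho=L_0/\kappa$. We claim that, for large $L_0$, $K\ge cN^{7/5}$ on functions supported where every ball of radius $\rho$ contains at most $N'$ particles.

Take a uniformly shifted grid of cubes of side $\rho$. Assign each particle to its cube with probability $p(x_i)$, and discard it otherwise. Here $p=\sin^2\vartheta$ is the same in all cubes, $\vartheta$ is smooth and compactly supported in a cube, $\rho^{-3}\int p^2=1-\delta$, and $|\nabla\vartheta|\le C_\delta/\rho$. Two particles are assigned to the same cube with probability $h(x_i-x_j)$, where $h(x)=\rho^{-3}\int p(y)p(y+x)dy$ with $p$ restricted to one cube. Lemma \ref{lem:dom}(a) in each cube gives
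\[
T+V_{hY}\ge N\Lambda(N')/N'-C_\delta N\rho^{-2}
\]
on the functions in question.

We have $\hat h\ge0$, $h(0)=1-\delta$ and $\int|k|^2\hat h(k)dk\le C_\delta\rho^{-2}$. The ratio $\hat Y(k-k')/\hat Y(k)$ lies between $(1+|k'|/m)^{-2}$ and $(1+|k'|/m)^2$. Since $m\rho\to\infty$, the Fourier transform of $(1-h)Y$ is $(\delta+o(1))\hat Y$, uniformly. So $(1-h)Y/(2\delta)$ is admissible, and $V_{(1-h)Y}\ge-2\delta(T+|\Lambda(N)|)$. Also $V_{\mathcal L}\ge-mN/2$, since $\mathcal L$ is positive definite. Using \eqref{apriori}, we obtain
\[
(1+C\delta)K\ge\bigl[A-A(1-\eps/2)^{2/5}-C\delta-C_\delta L_0^{-2}-o(1)\bigr]N^{7/5}.
\]
The claim follows by choosing $\delta$ small and then $L_0$ large.

\paragraph{Step 2: The partition.} Let $0\le\zeta\le1$ equal $1$ on $B_{3\rho}$ and $0$ outside $B_{4\rho}$, with $|\nabla\zeta|\le C/\rho$. Put $s(X)=N^{-1}\sum_i\zeta(x_i-\cc(X))$. Then $|\nabla s|^2\le C\kappa^2/N$. If a ball of radius $\rho$ contains more than $N'$ particles, its center is within $\sqrt3\rho$ of $\cc(X)$, and so $s>1-\eps/2$.

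Choose $\chi_g,\chi_b$ as Lipschitz functions of $s$, with $\chi_b=0$ for $s\ge1-\eps/2$ and $\chi_g=0$ for $s\le1-\eps$. Step 1 and the IMS formula give \eqref{center}, and the centering holds with $L=4L_0+1$. \qed

\section{Lower bound for the charging energy}\label{s:lower}

\subsection{Removal of exterior particles.}
\begin{lemma}\label{lem:remove}
Let $\Psi$ be normalized and $(\eps,L)$-centered, and let $r\ge(L+2)/\kappa$. Let $0\le\chi\le1$ satisfy $\chi=1$ on $B_r$ and $|\nabla\chi|\le\kappa$. Put $w=1-\chi^2$ and $\eta=\chi^2\sigma_\Psi+(w\sigma_\Psi)*y_m$. Then
\begin{equation}\label{remove}
\sum_i\int\Bigl(w-\frac{|\nabla w|}{2\kappa}-\frac{|\nabla\chi|^2}{\kappa^2}\Bigr)(x_i)\,\fe_i+D(\eta)\le(1+o(1))K[\Psi]+C\eps^{1/5}M(r-2/\kappa)+o(1),
\end{equation}
uniformly in $\Psi$, $r$ and $\chi$.
\end{lemma}

\begin{proof}
Remove particle $i$ with probability $w(x_i)$, and let $S$ be the set of removed particles. Then $|S|\le\eps N$ and $\mu\EE|S|\le M(r)$.

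\emph{Step 1: The remaining particles and the long-range interaction.} Condition on $S$ and on the positions of its particles. Let $\sigma'$ be the conditional mean charge density of the remaining particles. By Lemma \ref{lem:dom}(b) and \eqref{slope}, their conditional energy is at least
\[
\Lambda(N)+(1-\eps)\mu|S|+D(\sigma').
\]
For pairs that meet $S$, split the interaction as $\mathcal L+Y$. Put $\varsigma=\sum_{i\in S}e_iy_m(\cdot-x_i)$. Since $0\le\hat y_m\le1$, the $\mathcal L$ part contributes at least $2D(\sigma',\varsigma)+D(\varsigma)-m|S|/2$. By convexity, $\EE D(\sigma'+\varsigma)\ge D(\eta)$. Therefore
\begin{equation}\label{remove1}
K[\Psi]\ge\sum_i\int\Bigl[\tfrac12|\nabla_i\Psi|^2-\tfrac12|\nabla_i(\chi(x_i)\Psi)|^2+\mu w(x_i)|\Psi|^2\Bigr]+D(\eta)+\langle V_U\rangle-2\eps M(r),
\end{equation}
where $U(x,y)=(1-\chi^2(x)\chi^2(y))Y(x-y)$. Expand the square and use $\kappa|\Psi||\nabla_i\Psi|\le\fe_i$. This bounds the bracket from below by the integrand in \eqref{remove}.

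\emph{Step 2: The short-range interaction.} Let $0\le g\le1$ vanish on $B_{r-2/\kappa}$ and equal $1$ outside $B_{r-1/\kappa}$, with $|\nabla\sqrt g|\le\kappa$. The kernels $U$ and $gUg:=g(x)U(x,y)g(y)$ differ only if $|x-y|\ge1/\kappa$. So $|V_U-V_{gUg}|\le N^2\kappa e^{-m/\kappa}=o(1)$.

Up to a constant, the quadratic form of $Y$ is the square of the norm dual to $(\|\nabla f\|^2+m^2\|f\|^2)^{1/2}$. Multiplication by $\chi^2$ or by $g$ has norm at most $1+2\kappa/m$ for this norm. Hence, with $\delta_N=5\kappa/m$, the kernels $\frac12U':=\frac12(U+\delta_NY)$ and $\frac12gYg$ are admissible. By \eqref{apriori},
\[
V_{gUg}=V_{gU'g}-\delta_NV_{gYg}\ge V_{gU'g}-2\delta_NK .
\]

Now select each particle with probability $g(x_i)$, and let $S'$ be the selected set. Its mean $U'$-energy is $\langle V_{gU'g}\rangle$, its mean kinetic energy is at most $CM(r-2/\kappa)$, and $|S'|\le\eps N$. Lemma \ref{lem:dom}(a) gives $\lambda T+V_{U'}\ge4\Lambda(|S'|)/\lambda$ for the selected particles and any $\lambda>0$. Also $|\Lambda(|S'|)|\le C\eps^{2/5}\mu|S'|$. With $\lambda=\eps^{1/5}$ we find $\langle V_{gU'g}\rangle\ge-C\eps^{1/5}M(r-2/\kappa)$. Inserting these bounds in \eqref{remove1} proves the lemma.
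\end{proof}

\subsection{Exponential decay.}
\begin{proposition}\label{prop:decay}
Let $\delta\in(0,1/2)$, and let $\eps$ be small enough in terms of $\delta$. Then every normalized $(\eps,L)$-centered $\Psi$ satisfies
\[
M(r)\le C_{\delta,L}\,e^{-2(1-\delta)\kappa r}\bigl(N^{7/5}+K[\Psi]\bigr)+\frac{32}{\delta}\bigl(K[\Psi]+1\bigr)\qquad\text{for all }r\ge0.
\]
\end{proposition}

\begin{proof}
Let $\delta'=\delta/2$, $h>0$ and $w_0=\frac{\delta'}4e^{-2(1-\delta')h}$. Apply Lemma \ref{lem:remove} with the following radial function $w$. It increases linearly from $0$ to $w_0$ on $[r,r+1/\kappa]$. It then grows exponentially at rate $2(1-\delta')\kappa$, until it reaches $\delta'/4$ at $r+(h+1)/\kappa$. After that it is constant.

The factor in front of $\fe_i$ in \eqref{remove} is at least $-w_0$ on the first interval. It is at least $\delta'w-2w^2\ge0$ on the second, and it equals $\delta'/4$ on the third. Hence
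\[
M\Bigl(r+\frac{h+1}{\kappa}\Bigr)\le\Bigl(e^{-2(1-\delta')h}+\frac{C\eps^{1/5}}{\delta'}\Bigr)M\Bigl(r-\frac2\kappa\Bigr)+\frac8{\delta'}\bigl(K[\Psi]+1\bigr).
\]
Choose $h$ large and then $\eps$ small, so that the first factor on the right is at most $e^{-2(1-\delta)(h+3)}<1/2$. Iterate, starting from the radius $L/\kappa$, and use that $M(0)\le C(N^{7/5}+K[\Psi])$ by \eqref{apriori}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:lower}.}
Recall that $e^{-2\kappa R}=N^{-4/5}$. Put $r=(1+\delta)R$. Proposition \ref{prop:decay} with $\delta/2$ gives
\[
M(r-2/\kappa)\le\frac{65}{\delta}K[\Psi]+o(N^{3/5}).
\]
Apply Lemma \ref{lem:remove} with $\chi=\cos\vartheta$, where $\vartheta$ increases linearly from $0$ at $|x|=r$ to $\pi/2$ at $|x|=R'$. Then $|\nabla\chi|=o(\kappa)$. If $\eps$ is small enough, we obtain
\begin{equation}\label{lower1}
\mu\Bigl\langle\sum_iw(x_i)\Bigr\rangle+D(\eta)\le(1+\delta/2)K[\Psi]+o(N^{3/5}).
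\end{equation}
Let $f=f_{R'}$. By \eqref{cap}, $D(\eta)\ge\lambda\mu\int f\eta-\lambda^2\mu^2R'/2$. Since $\|f*y_m-f\|_\infty\le C/(mR)=o(1)$,
\[
\int f\eta=Q-\Bigl\langle\sum_ie_i(1-f(x_i))\Bigr\rangle+o(1)\Bigl\langle\sum_iw(x_i)\Bigr\rangle .
\]
By \eqref{lower1}, the last term is $o(K[\Psi]/\mu)+o(Q_*)$. Insert these bounds in \eqref{lower1}, and use that $w=1$ outside $B_{R'}$. This gives \eqref{lower}. \qed

\section{The tail of a neutral cluster}\label{s:tail}

In this section and the next we start from $a=b=n$, and we put $N=2n$. Fix $\delta\in(0,1/100)$, and set
\[
\beta=\frac{\delta}{10},\qquad\gamma=\frac\beta4,\qquad r=(1-\delta)R,\qquad\ell=\frac{N^{-\beta}}{\kappa},\qquad\fn=Ne^{-2\kappa r}=N^{1/5+4\delta/5}.
\]
Let $\mathcal C_1,\dots,\mathcal C_J$ be the cubes of a grid of side $\ell$ that are contained in the shell $B_r\setminus B_{r-1/\kappa}$. Then
\[
J\sim\frac{4\pi r^2}{\kappa\ell^3}=N^{3\beta+o(1)},\qquad\text{and we put}\qquad\fm:=\frac{\fn N^{-2\gamma}}{J}\to\infty .
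\]
By Proposition \ref{prop:decay}, we can fix $\eps<1/8$, with the corresponding $L$ from Lemma \ref{lem:center}, such that
\begin{equation}\label{shell}
M(r-1/\kappa)\le\mu\fn N^\gamma
\end{equation}
for all normalized $(\eps,L)$-centered $\Psi$ with $K[\Psi]\le N^{3/5}$. Let $n_j$ be the number of positive particles in $\mathcal C_j$.

\begin{proposition}\label{prop:tail}
There is a normalized, bosonic, $(\eps,L)$-centered state $\Theta$ with $K[\Theta]\le CN^{1/2+2\beta}$ such that, on its support, $n_j\ge\fm/2$ for at least $(1-2\delta)J$ indices $j$.
\end{proposition}

Apply \eqref{center} to a nonnegative bosonic approximate minimizer of $K$, and choose $z$ suitably. This gives a normalized, bosonic, $(\eps,L)$-centered $\Phi\ge0$ with
\[
K[\Phi]\le C\kappa^2/N .
\]
Write its variables as $(x,y,X)$, where $x$ is a positive particle, $y$ is a negative particle, and $X$ denotes the others. Put
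\[
K':=H_{n-1,n-1}-\Lambda(N-2)\ge0,\qquad2\mu':=\Lambda(N-2)-\Lambda(N)=(2+o(1))\mu,
\]
\[
K^0:=K'+2\mu'-\tfrac12\Delta_x-\tfrac12\Delta_y .
\]
If $\varphi_X$ is the potential generated by $X$, then $K=K^0+\varphi_X(x)-\varphi_X(y)-|x-y|^{-1}$. Let $K^\flat\ge0$ be obtained from $K$ by exchanging $x$ and $y$; this reverses the sign of $\varphi_X$. The Schwarz inequality in the Feynman--Kac formula gives
\begin{equation}\label{swap}
\bigl(e^{-tK^0}\sqrt{fg}\bigr)^2\le(e^{-tK}f)(e^{-tK^\flat}g)\qquad\text{pointwise, for }f,g\ge0 .
\end{equation}
Define $f^*(x,y,X)=\sqrt{f(x,y,X)f(y,x,X)}$. Then $\|f^*\|\le\|f\|$, and \eqref{swap} implies
\begin{equation}\label{super}
(e^{-tK}f)^*\ge e^{-tK^0}f^* .
\end{equation}
Finally, let $\tau=1/\mu$, $B=B_{L/\kappa}$ and $F(X)=\|\Phi(\cdot,\cdot,X)\|_{L^2(\R^6)}$.

\paragraph{Step 1: Removing a pair leaves the rest at low energy.} We claim that
\begin{equation}\label{weight}
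\langle F,e^{-\tau K'}F\rangle\to1 .
\end{equation}
In the Feynman--Kac formula for $\langle\Phi,e^{-\tau H}\Phi\rangle$, first integrate out the pair $(x,y)$ for a fixed path of $X$. Call the result $Z$. Apply the Schwarz inequality, in the Feynman--Kac measure of $X$, to the factors $\sqrt{F(X_0)F(X_\tau)}$ and $Z/\sqrt{F(X_0)F(X_\tau)}$. This gives
\[
\langle\Phi,e^{-\tau H}\Phi\rangle^2\le\langle F,e^{-\tau H_{n-1,n-1}}F\rangle\,\langle\tilde\Phi,e^{-\tau\tilde H}\tilde\Phi\rangle .
\]
Here $\tilde\Phi=\Phi(x,y,X)\Phi(x',y',X)/F(X)$ has norm $1$, and $\tilde H$ is $H_{n+1,n+1}$ without the interaction between the pairs $(x,y)$ and $(x',y')$.

We have $\tilde H\ge H_{n+1,n+1}-|x-x'|^{-1}-|y-y'|^{-1}$. Bound the last two terms by the hydrogen inequality $-\frac\lambda2\Delta-|x|^{-1}\ge-\frac1{2\lambda}$, in the variables $x'$ and $y'$, with $\lambda=1/\kappa$. Then apply Lemma \ref{lem:dom}(a) with two masses equal to $(1-\lambda)^{-1}$. The result is
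\[
\tilde H\ge\Lambda(N+2)-C\kappa=\Lambda(N)-(2+o(1))\mu .
\]
By Jensen's inequality, $\langle\Phi,e^{-\tau K}\Phi\rangle\to1$. Since $\Lambda(N-2)=\Lambda(N)+(2+o(1))\mu$, \eqref{weight} follows.

Consequently there are numbers $\eps_N\to0$ such that $\|1(K'>\eps_N\mu)F\|\to0$.

\paragraph{Step 2: The geometric mean in the bulk.} Put $F_1=\kappa^3\iint_{B\times B}\Phi\,dxdy$, so that $F_1\le CF$. By centering, $\PP(x,y\in B)\ge1-4\eps\ge1/2$. By symmetry and \eqref{apriori}, $\|\nabla_{x,y}\Phi\|^2\le C\kappa^2$. On $B\times B$ we have the interpolation inequality
\[
\|f\|_2^2\le\lambda\kappa^{-2}\|\nabla f\|_2^2+C_\lambda\kappa^6\|f\|_1^2\qquad(\lambda>0).
\]
Integrating it over $X$ with a small $\lambda$ gives $\|F_1\|\ge c$. Hence $\langle F,F_1\rangle\ge c$, and by Step 1 also $\langle F,e^{-\tau K'}F_1\rangle\ge c$.

Let $\Phi^0=e^{-\tau K^0}\Phi$, $\Phi_\tau=e^{-\tau K}\Phi$ and $\Phi^\flat=e^{-\tau K^\flat}\Phi$. The explicit heat kernel gives $\Phi^0\ge c\kappa^3e^{-\tau K'}F_1$ for $x,y\in B$. So $h:=\kappa^31_{B\times B}F$ satisfies $\|h\|\le C$ and $\langle h,(\Phi^0)^*\rangle\ge c$. By \eqref{swap}, $((\Phi^0)^*)^2\le\Phi_\tau^*(\Phi^\flat)^*$. Therefore
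\[
c\le\langle h,(\Phi^0)^*\rangle^2\le\langle h,\Phi_\tau^*\rangle\langle h,(\Phi^\flat)^*\rangle\le C\langle h,\Phi_\tau^*\rangle .
\]
Thus $F_2:=\kappa^3\iint_{B\times B}\Phi_\tau^*\,dxdy$ satisfies $\|F_2\|\le C$ and $\langle F,F_2\rangle\ge c$. By Step 1,
\begin{equation}\label{lowpart}
\|1(K'\le\eps_N\mu)F_2\|\ge c .
\end{equation}

\paragraph{Step 3: Propagation to the shell.} Let $t=r/\kappa$, so that $2\mu t=\kappa r=O(\log N)$. Put $\Psi=e^{-tK}\Phi_\tau$. Then
\begin{equation}\label{close}
\|\Psi-\Phi\|^2\le(t+\tau)K[\Phi]\le CN^{-1}\log N .
\end{equation}
By \eqref{lowpart}, $\|e^{-tK'}F_2\|\ge N^{-o(1)}$. Let $G\ge0$ be $e^{-tK'}F_2$ divided by its norm. From \eqref{super} and the explicit heat kernel we get
\begin{equation}\label{pointwise}
\Psi^*(x,y,X)\ge N^{-o(1)}\kappa^3\exp\Bigl(-\kappa r-\frac{\kappa(|x|^2+|y|^2)}{2r}\Bigr)G(X)\qquad\text{for all }x,y\in B_r .
\end{equation}

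\paragraph{Step 4: Most cubes are filled.} Let $\mathcal C_j^\circ$ be the cube concentric with $\mathcal C_j$ with half its side, and let $n_j^\pm$ count the particles of each sign in it. Let $\mathcal H_j$ be the set of $X$ with fewer than $\fm$ positive particles in $\mathcal C_j^\circ$. Integrate the square of \eqref{pointwise} over $\mathcal C_j^\circ\times\mathcal C_j^\circ\times\mathcal H_j$. By the Schwarz inequality and Bose symmetry,
\[
N^{-o(1)}(\kappa\ell)^6e^{-4\kappa r}\int_{\mathcal H_j}G^2\le\frac{\langle\Psi,n_j^+n_j^-1(n_j^+\le\fm+1)\Psi\rangle}{n^2}\le\frac{\fm+1}{n^2}\langle\Psi,n_j^-\Psi\rangle .
\]
By \eqref{shell} for $\Phi$ and by \eqref{close}, $\sum_j\langle\Psi,n_j^-\Psi\rangle\le3\fn N^\gamma$. Since $(\kappa\ell)^{-3}=JN^{o(1)}$,
\begin{equation}\label{holes}
\frac1J\sum_j\int_{\mathcal H_j}G^2\le N^{\gamma+o(1)}\frac{J\fm}{\fn}=N^{-\gamma+o(1)} .
\end{equation}

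Choose $0\le\phi_j\le1$, supported in $\mathcal C_j$ and equal to $1$ on $\mathcal C_j^\circ$, with $|\nabla\phi_j|^2\le C\ell^{-2}\phi_j$. Define
\[
\mathcal Y:=\frac1J\sum_j\min\Bigl\{1,\frac1\fm\sum_{e_i=1}\phi_j(x_i)\Bigr\},\qquad\text{so that}\qquad|\nabla\mathcal Y|^2\le C\ell^{-2}.
\]
By \eqref{holes}, there is a set of $X$ of $G^2$-measure $1-o(1)$ on which $\mathcal Y\ge1-\delta/2$ for all $x,y$. Integrate the square of \eqref{pointwise} over this set and over $x,y\in B$. This gives
\[
\|1(\mathcal Y\ge1-\delta/2)\Psi\|^2\ge N^{-o(1)}e^{-2\kappa r}\ge N^{-4/5}.
\]
By \eqref{close}, the event $\{\mathcal Y\ge1-\delta/2\}$ has probability at least $1/N$ in the state $\Phi$.

\paragraph{Step 5: Conditioning.} For $0\le k\le10$, let $y_k=1-\delta/2-k\delta/20$ and $p_k=\|1(\mathcal Y\ge y_k)\Phi\|^2\in[1/N,1]$. Some $k<10$ satisfies $p_{k+1}\le N^{1/10}p_k$. Let $\vartheta$ be the piecewise linear function of $\mathcal Y$ that rises from $0$ at $y_{k+1}$ to $\pi/2$ at $y_k$. The IMS formula and $K\ge0$ give
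\[
K[\Phi\sin\vartheta]\le K[\Phi]+C\ell^{-2}p_{k+1},\qquad\|\Phi\sin\vartheta\|^2\ge p_k .
\]
Let $\Theta$ be $\Phi\sin\vartheta$ divided by its norm. Then $K[\Theta]\le C\kappa^2+CN^{1/10}\ell^{-2}\le CN^{1/2+2\beta}$. On its support $\mathcal Y\ge1-\delta$, so at most $2\delta J$ cubes have $n_j<\fm/2$. This proves Proposition \ref{prop:tail}. \qed

\section{Proof of Proposition \ref{prop:upper}}\label{s:upper}

We keep the notation of Section \ref{s:tail}, with $n=b$. Replacing $a+b$ by $2b$ changes the scales \eqref{scales} only by factors $1+o(1)$. We will show that, for $0\le P\le Q_*$ and every integer $a\ge n+P+\delta Q_*$,
\begin{equation}\label{goal}
E(a,n)\le\Lambda(N)-\mu P+\frac{P^2}{2R}+C\delta\mu Q_* .
\end{equation}
This suffices. If $q\ge\delta Q_*$, take $P=q-\delta Q_*$. Otherwise use $E(a,n)\le\Lambda(N)$. Then let $\delta\to0$.

We describe the positive particles in Fock space, with annihilation operators $\fa(x)$, and keep the $n$ negative particles. On this space $K$ means $H-\Lambda(\hat N)$, where $\hat N$ is the total particle number. By convexity, Lemma \ref{lem:dom}(b) holds for mixed states on this space. From \eqref{slope} and $|\Lambda(k)|\le Ck^{7/5}$ we have
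\begin{equation}\label{slope2}
\Lambda(N+k)\ge\Lambda(N)-\mu k-o(\mu)|k|-C\mu N^{-1/2}k^2\qquad\text{for all }k\ge-N .
\end{equation}

Let $v_j\ge0$ be normalized, supported in $\mathcal C_j$, and obtained from one fixed smooth function by scaling and translation. For $\alpha=\sum_j\alpha_jv_j$, let $H^\alpha$ be obtained from $H$ by the Weyl shift $\fa\mapsto\fa+\alpha$. Let $\hat\sigma$ be the charge density operator, so that $V={:}D(\hat\sigma){:}$ in normal order. Then
\begin{equation}\label{even}
\tfrac12(H^\alpha+H^{-\alpha})=H+\tfrac12\|\nabla\alpha\|^2+\mathcal Q_\alpha+2D(\hat\sigma,|\alpha|^2)+D(|\alpha|^2),\qquad\mathcal Q_\alpha:={:}D(\bar\alpha\fa+\alpha\fa^*){:}\,.
\end{equation}
Note that $\|\nabla\alpha\|^2\le C\ell^{-2}\|\alpha\|^2$ and $D(|\alpha|^2)\le C\ell^{-1}\|\alpha\|^4$.

\paragraph{Step 1: Most modes are highly occupied.} Let $k_j$ be the occupation number of $v_j$; it commutes with $n_j$. Let $\Pi$ be the projection onto constants in $L^2(\mathcal C_j)$, and put $c_0=\|\Pi v_j\|^2>0$. Let $n_j'$ count the positive particles in the range of $1-\Pi$. By the Poincar\'e inequality and \eqref{shell}, the state $\Theta$ satisfies
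\begin{equation}\label{counts}
\sum_j\langle n_j\rangle\le J\fm N^{3\gamma},\qquad\sum_j\langle n_j'\rangle\le CJ\fm N^{3\gamma-2\beta}=o(J\fm).
\end{equation}

On the sector $n_j=k$ we have $k_j-c_0k=\sum_{i=1}^kO_i$, where $O=|v_j\rangle\langle v_j|-c_0$ satisfies $\Pi O\Pi=0$ and $\|O\|\le1$. For the component $\Theta_k$ in this sector, it follows that
\[
|\langle\Theta_k,O_1O_2\Theta_k\rangle|\le2\|\Theta_k\|\,\|(1-\Pi)_1\Theta_k\| .
\]
Chebyshev's inequality and summation over $k\ge\fm/2$ give
\[
\PP\bigl(n_j\ge\fm/2,\ k_j<c_0\fm/4\bigr)\le C/\fm+C\sqrt{\langle n_j'\rangle/\fm}.
\]
So the expected number of indices with $k_j\ge c_0\fm/4$ is at least $(1-2\delta-o(1))J$.

\paragraph{Step 2: Substitution of $c$-numbers.} For $z\in\mathbb C^J$, let $\mathcal P_z$ project the $J$ modes onto the coherent state with amplitudes $z_j$. Put
\[
\Omega:=\pi^{-J}\int\mathcal P_z|\Theta\rangle\langle\Theta|\mathcal P_z\,dz=\EE\,\Omega_z .
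\]
Here $z$ is regarded as random, and $\Omega_z$ is the normalized state given $z$. We use two standard facts.
\begin{itemize}[label={--}]
\item Given the occupation numbers $k_j$, the variables $|z_j|^2$ are independent, with Gamma distributions of shape $k_j+1$.
\item $\Omega$ is the average of the Weyl shifts of $\Theta$ by $\sum_j\zeta_jv_j$, where the $\zeta_j$ are independent complex Gaussians with $\EE|\zeta_j|^2=1$.
\end{itemize}
Call $j$ \emph{good} if $|z_j|^2\ge c_0\fm/8$, and let $J_g$ be the number of good indices. By Step 1 and the first fact, $\EE J_g\ge(1-3\delta)J$.

For the energy, average \eqref{even} over $\zeta$. In $\mathcal Q_\zeta$ only the terms $\fa^*\fa$ within a single cube survive, and they are bounded by $Cn_j/\ell$. Also $2D(\sigma_\Theta,|\zeta|^2)\le K[\Theta]+D(|\zeta|^2)$. Hence
\begin{equation}\label{OmegaH}
\Omega(H)-\Lambda(N)\le2K[\Theta]+C\bigl(J\ell^{-2}+\fn N^\gamma\ell^{-1}+J^2\ell^{-1}\bigr)=o(N^{3/5}).
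\end{equation}
Moreover, $\Omega(n_j)=\langle\Theta,n_j\Theta\rangle+1$.

\paragraph{Step 3: The trial states and their particle numbers.} Put $p=P/J$. Let $\alpha_j=pz_j/(2|z_j|^2)$ for good $j$, and $\alpha_j=0$ otherwise. Then $\bar\alpha_jz_j+\alpha_j\bar z_j=p$ for good $j$, and
\begin{equation}\label{alpha}
|\alpha_j|^2\le\frac{Cp^2}{\fm},\qquad\|\alpha\|^2\le\frac{CP^2}{J\fm}\le N^{1/5-3\delta/4+o(1)} .
\end{equation}
Let $\Omega_\pm$ be the average over $z$ of the Weyl shift of $\Omega_z$ by $\pm\alpha$.

Write the number of positive particles as $n+k$. The number of particles outside the $J$ modes has not been changed. In mode $j$, the occupation $k_j$ has been replaced by a Poisson variable with mean $|z_j\pm\alpha_j|^2$. So in the state $\Omega_\pm$,
\[
k=\pm pJ_g+\|\alpha\|^2+J+(\text{a centered variable of variance at most }C\fn N^\gamma).
\]
In particular,
\begin{equation}\label{number}
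\EE(k\mp pJ_g)^2=o(N^{2/5}).
\end{equation}
The same holds in $\Omega$, with $p=0$. By \eqref{slope2} and \eqref{OmegaH}, it follows that $\Omega(K)=o(N^{3/5})$.

\paragraph{Step 4: The sum of the two energies.} We evaluate \eqref{even} in $\Omega_z$ and average over $z$. By \eqref{alpha}, both $\|\nabla\alpha\|^2$ and $D(|\alpha|^2)$ are $o(N^{3/5})$. By Lemma \ref{lem:dom}(b), the term $2D(\hat\sigma,|\alpha|^2)$ contributes at most $\Omega(K)+\EE D(|\alpha|^2)=o(N^{3/5})$.

In $\mathcal Q_\alpha$, replace $|x-y|^{-1}$ on $\mathcal C_j\times\mathcal C_l$ by its average $d_{jl}$ over this set. The resulting normal ordered operator involves only the $J$ modes. Its expectation in $\Omega_z$ is therefore exactly
\[
\frac{p^2}2\sum_{j,l\text{ good}}d_{jl}\le\frac{p^2}2\sum_{j,l}d_{jl}=(1+o(1))\frac{P^2}{2r},
\]
where we used that the cubes fill a fraction $1-o(1)$ of a thin shell of radius $r$.

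To bound the error of this replacement, note that
\[
\bigl\|v_j(x)v_l(y)\bigl(|x-y|^{-1}-d_{jl}\bigr)\bigr\|_{L^2(\R^6)}\le h_{jl}:=\frac{C\ell}{(\ell+\operatorname{dist}(\mathcal C_j,\mathcal C_l))^2},\qquad\sum_lh_{jl}\le\frac{CR}{\ell^2}.
\]
Consider a normal ordered quadratic expression in $\fa,\fa^*$ whose kernel is supported in $\mathcal C_j\times\mathcal C_l$ and has $L^2$ norm at most $h_{jl}$. As a form, it is bounded by $Ch_{jl}(n_j+n_l+1)$. By \eqref{counts} and \eqref{alpha}, the mean error is at most
\[
C\,\frac{p^2}{\fm}\,\frac{R}{\ell^2}\,J\fm N^{3\gamma}\le C\frac{P^2}{R}\kappa\ell N^{3\gamma}=C\frac{P^2}{R}N^{-\gamma}.
\]
Altogether,
\begin{equation}\label{sum}
\Omega_+(H)+\Omega_-(H)\le2\Lambda(N)+\frac{P^2}{r}+o(\mu Q_*).
\end{equation}

\paragraph{Step 5: Conclusion.} Put $P'=p\,\EE J_g\in[(1-3\delta)P,P]$. Since $f_r=1$ on all the cubes,
\[
\int f_r\sigma_{\Omega_-}=\int f_r\sigma_\Omega-P'+\EE\|\alpha\|^2=-P'+o(Q_*).
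\]
Here we used \eqref{cap} and $D(\sigma_\Omega)\le\Omega(K)$. Lemma \ref{lem:dom}(b), \eqref{cap}, \eqref{slope2} and \eqref{number} now give
\[
\Omega_-(H)\ge\Lambda(N)+\mu P'+\frac{P'^2}{2r}-o(\mu Q_*).
\]
Subtracting this from \eqref{sum} shows that $\Omega_+(H)$ is bounded by the right-hand side of \eqref{goal}.

It remains to fix the particle number. We have $\Omega_+(H)\ge\EE\,E(n+k,n)$. If $k\le P+\delta Q_*$, then $E(n+k,n)\ge E(a,n)$ by monotonicity. By \eqref{number}, the opposite event has probability $o(1)$. On it, \eqref{slope2} and $E(a,n)\le\Lambda(N)$ give
\[
E(n+k,n)\ge E(a,n)-C\mu(k+N^{-1/2}k^2).
\]
Since $\EE k^2\le CQ_*^2$, the Schwarz inequality yields $\Omega_+(H)\ge E(a,n)-o(\mu Q_*)$. This proves \eqref{goal}. \qed

\section{Proof of Proposition \ref{prop:non}}\label{s:non}

Suppose that $Q\ge(1+\eps_0)Q_*$ and that there is a ground state. We regard it as a real, translation invariant function $\psi$ on $\R^{3N}$, normalized so that $\Psi:=\omega_0\psi$ has norm $1$. Expectations refer to $\Psi$. For translation invariant functions they agree with expectations in the ground state. Put $K_0=E(a,b)-\Lambda(N)$. The eigenvalue equation gives, for real, bounded, Lipschitz $F$,
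\begin{equation}\label{gs}
K[F\Psi]=K_0\|F\Psi\|^2+\tfrac12\|\psi\nabla(F\omega_0)\|^2\le K_0\|F\Psi\|^2+\|\Psi\nabla F\|^2+\|\psi F\nabla\omega_0\|^2 .
\end{equation}
The last term is at most $C\kappa^2N^{-1}\|F\|_\infty^2$. If $F$ is translation invariant, it is at most $C\kappa^2N^{-1}\|F\Psi\|^2$.

\paragraph{Step 1: Cutting by planes.} Let $s>0$, and let $\vartheta$ rise linearly from $0$ to $\pi/2$ on $[0,s]$ and be constant on each side of this interval. For a unit vector $\nu$ and $t\in\R$, put $p(x)=\sin^2\vartheta(\nu\cdot x-t)$. For fixed $u\in B_1$, put particle $i$ into a first group with probability $p(x_i-\cc(X)+u/\kappa)$, and into a second group otherwise.

These labels define a translation invariant partition of unity. Its IMS error is
\[
\frac12\sum_i\bigl|\nabla_X\,\vartheta\bigl(\nu\cdot(x_i-\cc(X)+u/\kappa)-t\bigr)\bigr|^2,
\]
which is at most $Cs^{-2}$ times the number of particles in the transition layer. By subadditivity, the energies of the two groups add up to at least $E(a,b)$. So, in the ground state, the mean interaction between the groups is at most the mean IMS error.

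Average over $u$ with density $\omega^2$; the shifted positions then have the law $|\Psi|^2$. Average also over $\nu$, with the normalized measure $d\nu$, and integrate over $t>\rho$, where $\rho\in[-\infty,\infty)$. We get
\begin{equation}\label{cut}
\Bigl\langle\sum_{i<j}e_ie_j\frac{k_\rho(x_i,x_j)}{r_{ij}}\Bigr\rangle\le\frac Cs\bigl\langle\#\{i:|x_i|>\rho\}\bigr\rangle,
\end{equation}
where
\[
k_\rho(x,y):=\int d\nu\int_\rho^\infty\bigl[p(x)(1-p(y))+p(y)(1-p(x))\bigr]dt .
\]
The integrand lies between $|p(x)-p(y)|$ and $|p(x)-p(y)|+1(0<p(x)<1)$. Hence
\begin{equation}\label{kbounds}
0\le k_\rho\le k_{-\infty},\qquad\tfrac12|x-y|\le k_{-\infty}(x,y)\le\tfrac12|x-y|+s .
\end{equation}
We also need the lower bound
\begin{equation}\label{klower}
k_\rho(x,y)\ge c|x-y|\qquad\text{if }\rho\ge s\text{ and }|x|\ge\max\{|y|,8\rho\},
\end{equation}
with an absolute constant $c$. To see it, restrict to the cap $\nu\cdot x\ge|x|/2$. The function $v\mapsto\int_\rho^\infty\sin^2\vartheta(v-t)dt$ is nondecreasing, and it has slope $1$ for $v\ge|x|/4$. So the $t$-integral is at least $\min\{|\nu\cdot(x-y)|,|x|/4\}\ge|\nu\cdot(x-y)|/8$. Averaging over the cap gives \eqref{klower}.

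\paragraph{Step 2: A rough bound on the charge.} By \eqref{apriori}, $\langle T\rangle\le CN^{7/5}$. Since $\langle r_{ij}^{-1}\rangle\le\|\nabla_i\Psi\|$, we have $\sum_{i<j}\langle r_{ij}^{-1}\rangle\le CN^{11/5}$. Taking $\rho=-\infty$ and $s=N^{-3/5}$ in \eqref{cut} gives $Q^2\le CN^{8/5}$. So $Q=o(N)$, and Proposition \ref{prop:upper} and \eqref{slope} imply
\begin{equation}\label{Kzero}
K_0\le\mu(Q-Q_*/2)+o(\mu Q).
\end{equation}

From now on, fix $\Gamma\ge12$ and $\delta\in(0,1/20)$, to be chosen at the end. Take $\eps$ so small that Propositions \ref{prop:lower} and \ref{prop:decay} apply, and take $\chi_g,\chi_b$ from Lemma \ref{lem:center}. Set
\[
\rho=\Gamma R,\qquad s=\frac1{\kappa\sqrt{\log N}} .
\]
Let $n_{\rm out}$ be the number of particles outside $B_{2R}$, and let $n_-$ be the number of negative ones among them. Let $n_{\rm far}$ be the number of positive particles outside $B_{8\rho}$.

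\paragraph{Step 3: The number of exterior particles.} We claim that
\begin{equation}\label{nout}
\PP\bigl(n_{\rm out}>(1+3\delta)Q\bigr)\le N^{-40}.
\end{equation}
Let $0\le\zeta\le1$ vanish on $B_{1.2R}$ and equal $1$ outside $B_{1.5R}$, with $|\nabla\zeta|^2\le CR^{-2}\zeta$. Put $\tilde n=\sum_i\zeta(x_i-\cc(X))$. Then $|\nabla\tilde n|^2\le CR^{-2}\tilde n$, and $\tilde n\ge n_{\rm out}$ on the support of $\Psi$.

By \eqref{center} and by \eqref{lower} with $\lambda=0$, we have $K\ge(1+\delta/2)\mu Q$ on functions supported in $\{\tilde n\ge(1+2\delta)Q\}$. Let $F$ be a function of $\tilde n$ with this support. Then \eqref{gs} and \eqref{Kzero} give
\[
\tfrac14\delta\mu Q\|F\Psi\|^2\le\|\Psi\nabla F\|^2 .
\]
Let $F$ rise linearly from $0$ to $1$ between the consecutive levels $l_j$ and $l_{j+1}$, where $l_j=(1+2\delta+j\delta/100)Q$ and $0\le j<100$. We find
\[
\PP(\tilde n\ge l_{j+1})\le\frac{C_\delta}{\mu R^2Q^2}\PP(\tilde n\ge l_j)\le N^{-2/5}\PP(\tilde n\ge l_j).
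\]
Iterating proves \eqref{nout}. By the Schwarz and Hardy inequalities, the exceptional event in \eqref{nout} contributes $o(1)$ to the counts and interaction terms below.

\paragraph{Step 4: Their signs and positions.} By \eqref{center}, \eqref{gs} and \eqref{Kzero},
\[
K[\chi_g\Psi]+K[\chi_b\Psi]\le K_0+o(1),\qquad N^{7/5}\|\chi_b\Psi\|^2=O(\mu Q).
\]
In particular $\|\chi_b\Psi\|\to0$. Apply \eqref{lower} to $\chi_g\Psi$ and use \eqref{Kzero}. The choice $\lambda=1$ shows that, in this state,
\[
\Bigl\langle\#\{i:e_i=-1,\ |x_i|>R'\}+\sum_{e_i=1,\ |x_i|>R'}\frac{R'}{|x_i|}\Bigr\rangle\le C\delta Q .
\]
For $\lambda=1+\eps_0$, each term of the sum in \eqref{lower} is at least $-\eps_0$. So the mean number of particles outside $B_{R'}$ is at least
\[
Q-(1+\eps_0/2)Q_*-C\delta Q/\eps_0\ge\eps_0Q/4-C\delta Q/\eps_0 .
\]
We return to $\Psi$, using \eqref{nout} for the part $\chi_b\Psi$. The result is
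\begin{equation}\label{signs}
\langle n_-\rangle\le C\delta Q,\qquad\langle n_{\rm far}\rangle\ge\eps_0Q/4-C\delta(\Gamma+\eps_0^{-1})Q .
\end{equation}
Finally, apply Proposition \ref{prop:decay} to $\chi_g\Psi$ and \eqref{apriori} to $\chi_b\Psi$. Since the localization can only increase the $\fe_i$, the state $\Psi$ satisfies
\begin{equation}\label{Mout}
M(2R)=O(\mu Q).
\end{equation}

\paragraph{Step 5: The exterior pairs.} Let $0\le\theta\le1$ equal $1$ on $B_{2R}$ and $0$ outside $B_{3R}$, with $|\nabla\sqrt{1-\theta}|\le C/R$. For $|y|\le3R$ we have
\[
k_\rho(x,y)=\mathcal W(x):=\int d\nu\int_\rho^\infty p(x)\,dt .
\]
The function $\mathcal W$ is $1$-Lipschitz, vanishes on $B_\rho$, and satisfies $0\le\mathcal W(x)\le|x|/4$. So the sum in \eqref{cut} equals $I_1+I_2$, where
\[
I_1=\sum_{i<j}e_ie_j(1-\theta(x_i))(1-\theta(x_j))\frac{k_\rho(x_i,x_j)}{r_{ij}},\qquad I_2=\sum_{i\ne j}e_ie_j\frac{\mathcal W(x_i)\theta(x_j)}{r_{ij}} .
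\]

Pairs of equal sign contribute at least $c\,n_{\rm far}(n_{\rm far}-1)$ to $I_1$, by \eqref{klower}. For pairs of opposite sign we use $k_\rho/r_{ij}\le\frac12+s/r_{ij}$. The constant $\frac12$ costs at most $C\delta Q^2$, by \eqref{nout} and \eqref{signs}. For the other term, let $i$ be a negative particle and fix all other positions. The inequality $\int|g|^2/|x-y|\,dx\le\|g\|\|\nabla g\|$ gives
\[
\int\frac{1-\theta(x_i)}{r_{ij}}|\Psi|^2dx_i\le\frac C\kappa\int_{|x_i|>2R}\fe_i\,dx_i .
\]
The number of positive particles outside $B_{2R}$ does not depend on $x_i$, and by \eqref{nout} we may assume that it is at most $2Q$. By \eqref{Mout}, the cost of this term is at most $CsQM(2R)/\kappa=O(s\kappa Q^2)=o(Q^2)$. Therefore
\begin{equation}\label{I1}
\langle I_1\rangle\ge c\langle n_{\rm far}\rangle^2-C\delta Q^2-o(Q^2).
\end{equation}

\paragraph{Step 6: The interaction with the bulk.} Put $\rho_1=\rho/2$. For unit vectors $\nu$, define
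\[
u_\nu(x)=\mathcal W(x)\frac{|x|^2-\rho_1^2}{|x-\rho_1\nu|^3},\qquad g_\nu(y)=\theta(y)\Bigl(\frac{\rho_1}{|\rho_1\nu-y|}-1\Bigr).
\]
The function $u_\nu$ vanishes on $B_\rho$, and
\[
0\le u_\nu\le C,\qquad|\nabla u_\nu|\le C/\rho,\qquad\|\nabla g_\nu\|^2\le CR^3/\rho^2 .
\]
The Poisson formula for the exterior of $B_{\rho_1}$ gives
\[
\frac{\mathcal W(x)\theta(y)}{|x-y|}=\frac{\mathcal W(x)}{|x|}\theta(y)+\int u_\nu(x)g_\nu(y)\,d\nu .
\]

If $n_{\rm out}\le(1+3\delta)Q$, then $\sum_je_j\theta(x_j)\in[-3\delta Q,3Q]$. By \eqref{nout} and \eqref{signs}, the first term therefore contributes at least $-C\delta Q^2$ to $\langle I_2\rangle$.

For the second term, put $F_\pm^2=Q+\sum_{e_i=\pm1}u_\nu(x_i)$, so that $\sum_ie_iu_\nu(x_i)=F_+^2-F_-^2$. By \eqref{nout}, $\|F_\pm\Psi\|^2\le CQ$ and $\|\Psi\nabla F_\pm\|^2\le C\rho^{-2}$. By \eqref{gs} and \eqref{Kzero}, it follows that $K[F_\pm\Psi]\le C\mu Q^2$. These constants are absolute. Now apply Lemma \ref{lem:dom}(b) and \eqref{cap} to $F_\pm\Psi$:
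\[
\Bigl|\Bigl\langle F_\pm^2\sum_je_jg_\nu(x_j)\Bigr\rangle\Bigr|\le\|\nabla g_\nu\|\,\|F_\pm\Psi\|\sqrt{K[F_\pm\Psi]}\le C\frac R\rho Q\sqrt{QQ_*}\le C\Gamma^{-1}Q^2 .
\]
Hence
\begin{equation}\label{I2}
\langle I_2\rangle\ge-C(\delta+\Gamma^{-1})Q^2 .
\end{equation}

\paragraph{Step 7: Conclusion.} The right-hand side of \eqref{cut} is at most $CQ\kappa\sqrt{\log N}$. This is $o(Q^2)$, because $Q\ge Q_*=\frac15\kappa\log N$. Combining this with \eqref{I1} and \eqref{I2}, we obtain
\[
\langle n_{\rm far}\rangle^2\le C(\delta+\Gamma^{-1})Q^2+o(Q^2)
\]
with an absolute constant $C$. Choose first $\Gamma$ large and then $\delta$ small, in terms of $\eps_0$. For large $N$ this contradicts \eqref{signs}. \qed

\end{document}
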